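\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\eps}{\varepsilon}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\dd}{\;\mathrm d}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

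\title[High powers, ratios and $n$-level densities]{High powers, ratios and $n$-level densities for geometric families over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pulling back a self-dual $\ell$-adic sheaf on the complement of a hypersurface along rational curves of growing degree gives a family of $L$-functions over $\F_q(t)$. Examples include hyperelliptic curves, non-Galois covers of any degree lying on $\PP^1\times\PP^1$, and elliptic curves ordered by height. We assume that the monodromy has order prime to $q$ and, in the orthogonal case, that the root number varies. For $q$ large and fixed, we prove the Katz--Sarnak prediction for the $n$-level densities of every such family, with Fourier support as large as a power of $q$. We also compute the expected traces of high powers of Frobenius, and we prove the moment and ratios formulas with a power saving. The proof rests on a linear recurrence in the degree, obtained by letting the rational curves acquire base points.
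\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a curve $C$ of genus $g$ over $\F_q$, the numerator of the zeta function is $\det(1-u\sqrt q\,\Theta_C)$ with $\Theta_C\in\USp(2g)$. In a family of curves, or of $L$-functions, these classes equidistribute in the monodromy group as $q\to\infty$. Katz and Sarnak \cite{KS} conjectured that the same group governs the low-lying zeros when $q$ is fixed and $g\to\infty$. If $U$ is a unitary matrix of size $R$ with eigenangles $\theta_j$, and $\phi$ is a Schwartz function on $\mathbb R^k$, the statistic in question is
\[
W_\phi(U)=\sum_{j_1,\dots,j_k}\sum_{h\in\mathbb Z^k}\phi\Bigl(\bigl(R(\tfrac{\theta_{j_i}}{2\pi}-h_i)\bigr)_i\Bigr)
=R^{-k}\sum_{n\in\mathbb Z^k}\hat\phi(n/R)\prod_{i=1}^k\Tr U^{n_i}.
\]
The $k$-level density is recovered from these sums by inclusion--exclusion. Large support of $\hat\phi$ thus means high powers of Frobenius.

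Rudnick \cite{Rud} treated the one-level density of hyperelliptic curves with support in $(-2,2)$. Bucur, Costa, David, Guerreiro and Lowry-Duda \cite{BCDGL} gave a method that applies to many families, and used it for cyclic covers and cubic non-Galois covers; see \cite{Ahl} for later work on the cubic case. In all of these results the support is bounded independently of $q$. That restriction was lifted for hyperelliptic curves by Wang, building on the moment theorem of \cite{BDPW,MPPRW}.

\begin{theorem}{\cite[Theorem 1.3]{Wang}}
Fix $A>0$ and let $q$ be odd and sufficiently large in terms of $A$. For even $\phi$ with $\operatorname{supp}\hat\phi\subset[-A,A]$, the one-level density of the curves $y^2=f(t)$, with $f$ monic and squarefree of degree $2g+1$, tends to the symplectic limit as $g\to\infty$.
\end{theorem}

The input is uniform twisted homological stability for braid groups. For other families, \cite{Wang} gives a ratios formula conditional on stability and on Betti number bounds. We obtain unconditional results for a general class of geometric families, of the kind considered by Sarnak, Shin and Templier \cite{SST}.

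Let $\F_q$ have odd characteristic $p$, let $\ell\ne p$, and identify $\Ql$ with $\mathbb C$. Let $\mathbb G_m$ act on $W=\A^r$ by $u\cdot e=(u^{w_i}e_i)_i$, with positive weights $w_i$ prime to $p$. Let $\Delta$ be \emph{any} squarefree weighted homogeneous polynomial, of degree $\delta$, and put $W^\circ=\{\Delta\ne0\}$. Let $\cF$ be an equivariant lisse sheaf of rank $d$ on $W^\circ$ that is self-dual, pure of weight $0$, and geometrically irreducible and non-constant. We assume that the image of its geometric monodromy has order prime to $p$. Put
\[
A_m=\bigoplus_iH^0(\PP^1,\mathcal O(w_im)),\qquad U_m=\{f\in A_m:\Delta(f)\text{ is a squarefree binary form}\}.
\]
For $f\in U_m$, the $L$-function of $f^*\cF$ is the characteristic polynomial of Frobenius on $V_f=H^1(\PP^1,j_*f^*\cF)(1/2)$. Write $V=V^\fix\oplus V^\new$, where $V^\fix$ consists of the geometric invariants on $U_m$. It contributes a factor common to the whole family. Let $R$ be the rank of $V^\new$ and $\Theta_f$ the Frobenius class on it.

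If $\cF$ is orthogonal, we call the family \emph{symplectic} and put $G_m=\USp(R)$. If $\cF$ is symplectic, we call the family \emph{orthogonal} and put $G_m=\mathrm O(R)$. In the orthogonal case we also assume that the root number varies, meaning that $\det V$ is geometrically non-constant for $m\ge2$. We write $\langle\,\cdot\,\rangle_m$ for the average over $U_m(\F_q)$.

Here are three examples, all with $V^\fix=0$.
\begin{enumerate}
\item For $r=1$, $w_1=2$ and $\cF$ the quadratic Kummer sheaf, we get all hyperelliptic curves of genus $m-1$.
\item Let $W$ be the space of binary forms of degree $n$, with $3\le n<p$. Let $\Delta$ be the discriminant and $\cF$ the standard representation of $S_n$. We get the zeta functions of the smooth curves of bidegree $(n,m)$ that are simply branched over $\PP^1$. For $n=3$ these are cubic non-Galois covers.
\item For $p\ge5$, $\ell=2$, weights $(4,6)$ and $\Delta=4a^3+27b^2$, we get the elliptic curves $y^2=x^3+a(t)x+b(t)$ of height $m$ with squarefree discriminant. The root number varies because a node of the surface gives a Picard--Lefschetz reflection.
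\end{enumerate}

Fix $k\ge1$. Throughout, $c$, $C$ and $q_0$ denote positive constants that depend only on $k,r,w_i,\delta,d$ and may change from line to line. We always take $m\ge C$.

\begin{theorem}\label{thm:density}
Fix $q\ge q_0$. If $\phi$ is a Schwartz function on $\mathbb R^k$ with $\operatorname{supp}\hat\phi\subset[-q^c,q^c]^k$, then as $m\to\infty$,
\[
\langle W_\phi(\Theta_f)\rangle_m=\int_{G_m}W_\phi(U)\dd U+o(1).
\]
For a symplectic family with $R=2g$, and $1\le n\le q^cg$, we have
\[
\langle\Tr\Theta_f^n\rangle_m=\int_{\USp(2g)}\Tr U^n\dd U+O\bigl(q^{-c\min(n,\,|n-2g|,\,g)}\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:rank}
Fix $q\ge q_0$ and let $m\to\infty$. Outside a proportion $O(q^{-c})$ of the family, $\det(1-x\Theta_f)$ vanishes at $x=1$ to the least order allowed by its functional equation. In an orthogonal family, the orders $0$ and $1$ each have proportion $\frac12+O(q^{-c})$.
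\end{corollary}

For the ratios, put
\[
Z(U)=\frac{\prod_{i=1}^k\det(1-x_iU)}{\prod_{j=1}^k\det(1-y_jU)},\qquad
H(x,y)=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_{i\le j}(1-x_ix_j)\prod_{i<j}(1-y_iy_j)},
\]
with $\le$ and $<$ exchanged in the orthogonal case. Let $\cE$ be the set of all subsets of $\{1,\dots,k\}$ in the symplectic case, and of those of even size in the orthogonal case. For $\eps\in\cE$, write $x^\eps=\prod_{i\in\eps}x_i$, and let $x_\eps$ be the vector obtained from $x$ by inverting the $x_i$ with $i\in\eps$.

\begin{theorem}\label{thm:ratios}
Fix $q\ge q_0$. The coefficientwise limit $F(x,y)=\lim_m\langle Z(\Theta_f)\rangle_m$ exists, and $F/H$ is holomorphic for $|x_i|,|y_j|\le3$. For $\frac12\le|x_i|\le2$ and $|y_j|\le1-q^{-c}$,
\[
\langle Z(\Theta_f)\rangle_m=\sum_{\eps\in\cE}x^{\eps R}F(x_\eps,y)+O(q^{-cm}).
\]
\end{theorem}

This is the prediction of \cite{CFZ}, with the main term written as in \cite{Wang}. At $y=0$ it is the moment conjecture of \cite{CFKRS}. We do not reach unbounded support for a single $q$, and we do not treat unitary families.

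As in \cite{Saw,BDPW}, everything is deduced from an estimate for irreducible characters; this is done in Section~\ref{sec:traces}. Section~\ref{sec:local} treats characters of small degree. Sections~\ref{sec:degen} and~\ref{sec:rec} contain the main argument: up to a small error, the average of $Z$ satisfies the same linear recurrence in $m$ as the Haar integral of $Z$. The recurrence carries information down from very large $m$, where any given character has small degree. Section~\ref{sec:betti} bounds the Betti numbers.

The principle that vanishing in homological degree zero spreads to a linear range comes from work on braid groups \cite{EVW}; see especially \cite[Theorem 1.1.1]{ES}. Taking cones of several stabilization operators at once appears in \cite{LL}. No braid group is available for a general $U_m$, and we use Artin's vanishing theorem instead.

\section{Traces, ratios and densities}\label{sec:traces}

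Let $\chi_\lambda$ be the irreducible character of $G_m$ indexed by the partition $\lambda$. We say that $\lambda$ is \emph{in the hook} if $\lambda_{k+1}\le k$. The following theorem is proved in Section~\ref{sec:betti}.

\begin{theorem}\label{thm:char}
Let $q\ge q_0$. There are numbers $\gamma_\lambda$, independent of $m$, with $\gamma_\emptyset=1$ and $|\gamma_\lambda|\le Cq^{-|\lambda|/8}$, such that every irreducible character of $G_m$ with $\lambda$ in the hook satisfies
\[
|\langle\chi_\lambda(\Theta_f)\rangle_m-\gamma_\lambda|\le(2+|\lambda|/m)^{Cm}q^{-cm}.
\]
\end{theorem}

We recall some facts about $G_m$. The series $Z$ is the graded character of
\[
\cZ(V^\new),\qquad\text{where }\ \cZ(V)=(\textstyle\bigwedge V)^{\otimes k}\otimes(\operatorname{Sym}V)^{\otimes k},
\]
in the variables $-x_i$ and $y_j$. It equals $\sum_\lambda s_\lambda(U)s_\lambda(y/x)$. The hook Schur functions $s_\lambda(y/x)$ vanish outside the hook and are linearly independent inside it \cite{BR}. Moreover $s_\lambda(U)-\chi_\lambda(U)$ is a sum of characters $\chi_\mu$ with $\mu\subsetneq\lambda$. So the coefficients of $Z$ span the same space as the $\chi_\lambda$ in the hook.

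With $l$ variables $y_j$ and $R\ge2l$, Littlewood's identity and the ratios theorem for $G_m$ \cite{BG,HPZ} read
\begin{equation}\label{eq:littlewood}
\prod_j\det(1-y_jU)^{-1}=H(0,y)\sum_\lambda\chi_\lambda(U)s_\lambda(y),\qquad
\int_{G_m}Z\dd U=\sum_{\eps\in\cE}x^{\eps R}H(x_\eps,y).
\end{equation}
Adding $|\mu|$ further denominators and comparing coefficients gives
\begin{equation}\label{eq:haar}
\int_{G_m}Z\chi_\mu\dd U=\sum_{\eps\in\cE}x^{\eps R}H(x_\eps,y)s_\mu(y/x_\eps)\qquad(R\ge2k+2|\mu|).
\end{equation}

Let $\varpi=\sum\gamma_\mu\chi_\mu$, summed over $\mu$ in the hook with $|\mu|\le R/4$. We shall see that $R\asymp m$. A summand $\Pi$ of a graded piece of $\cZ$ of total degree $n$ then has dimension at most $(2+n/m)^{Cm}$, so Theorem~\ref{thm:char} gives
\begin{equation}\label{eq:weighted}
\Bigl|\langle\Tr\Pi(\Theta_f)\rangle_m-\int_{G_m}\varpi\Tr\Pi\dd U\Bigr|\le(2+n/m)^{Cm}q^{-cm}.
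\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The trace $\Tr U^n$ is an alternating sum of $n$ Schur functions of hook shape, and each of these is the character of a summand of some $\bigwedge^a\otimes\operatorname{Sym}^{n-a}$. Hence, for $c_1$ small and $|n_i|\le q^{c_1}R$, \eqref{eq:weighted} shows that
\[
\Bigl\langle\prod_i\Tr\Theta_f^{n_i}\Bigr\rangle_m=\int\varpi\prod_i\Tr U^{n_i}\dd U+O(q^{-cm}).
\]

On $\USp(2g)$, the Weyl character formula writes $\Tr U^n$ as a signed sum of characters $\chi_\mu$. They are obtained by replacing one exponent $j\in\{1,\dots,g\}$ of the Weyl denominator by $n+j$ or $|n-j|$. The nontrivial ones have $|\mu|=n$, which happens at most $n$ times, or $|\mu|=n-2j$ with $n-j>g$. In the second case $|\mu|\ge|n-2g|$. This proves the statement on traces.

For the first statement, since $\sum|\gamma_\mu|<\infty$, it suffices to show that $\|W_\phi\|_2$ is bounded and that $\int W_\phi\chi_\mu\to0$ for each fixed $\mu\ne\emptyset$. Put $B=\sum_j(1+R|\theta_j|)^{-2}$, with $|\theta_j|\le\pi$. On each component of $G_m$ the free eigenangles form a determinantal process with kernel $O(R)$, so all moments of $B$ are bounded. We have
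\[
|W_\phi|\ll B^k,\qquad\sum_j|\theta_j\,\partial_jW_\phi|\ll B^k.
\]
The character $\chi_\mu$ is a fixed polynomial in the $\Tr U^n$ with $n\le|\mu|$, and these have bounded moments \cite{DS}. So $|\partial_j\chi_\mu|\le|\theta_j|B'$ for a function $B'$ with bounded moments. Finally, $\chi_\mu$ is an eigenfunction of the Laplacian with eigenvalue $\gg R$. Integration by parts gives
\[
\int W_\phi\chi_\mu\ll\frac1R\int|\nabla W_\phi\cdot\nabla\chi_\mu|\ll\frac1R\int B^kB'\ll\frac1R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Take $\phi(u)=\phi_0(q^cu)$, where $\phi_0\ge0$, $\phi_0(0)=1$ and $\operatorname{supp}\hat\phi_0\subset[-1,1]$. By Theorem~\ref{thm:density}, the average order of vanishing is $O(q^{-c})$ in the symplectic case and at most $\frac12+O(q^{-c})$ in the orthogonal case. In the latter, Theorem~\ref{thm:char} with $\lambda=(1^R)$ shows that the root number equidistributes.
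\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratios}]
The series $\mathcal A=\sum\gamma_\mu s_\mu(y/x)$ converges for $|x_i|,|y_j|\le3$, and its tail beyond $R/4$ is $O(q^{-cm})$. Letting $m\to\infty$ in \eqref{eq:weighted} and \eqref{eq:haar} gives $F=H\mathcal A$.

Now sum \eqref{eq:weighted} over all graded pieces, with $|x_i|\le3$ and $|y_j|\le1-q^{-c_1}$. The total error is at most $(Cq^{c_1})^{Cm}q^{-cm}$, which is acceptable for small $c_1$. By \eqref{eq:haar}, this proves the formula when $|x_i|=r_i^{\pm1}$, for fixed distinct $r_i\in(2,3)$. Since $\mathcal A$ is symmetric in the $x_i$, the main term is, up to a monomial, an alternating function divided by the Weyl denominator. It is therefore holomorphic on the product of annuli, and the maximum principle completes the proof.
\end{proof}

\section{Local densities and monodromy}\label{sec:local}

In Sections~\ref{sec:local} and~\ref{sec:rec}, $Q$ runs over the powers of $q$ and
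\[
E_m[\varphi]=Q^{-\dim A_m}\sum_{f\in U_m(\F_Q)}\varphi(f).
\]
In these sections the constants implied by $\ll$ and $O$ are independent of $Q$, but may depend on $m$ and on all degrees involved. Estimates for power series are meant coefficientwise.

Let $\mult(f)$ be the total multiplicity of the multiple roots of $\Delta(f)$, with $\mult(f)=\infty$ if $\Delta(f)=0$. Let $\cG$ be the pullback of $j_*\cF$ to $A_m\times\PP^1$ under evaluation, where $j:W^\circ\to W$. Over $U_m$ it is the fibrewise middle extension.

\begin{lemma}\label{lem:codim}
For $n\le m$, the locus $\mult(f)\ge n$ has codimension at least $n/2\delta$ in $A_m$.
\end{lemma}

\begin{proof}
Let $i\ge2$. Among jets modulo $t^i$, those with $\ord\Delta\ge i$ have codimension at least $2$, because $\Delta$ is squarefree. They also have codimension at least $i/\delta$. Indeed, after a linear change $\Delta$ is monic of degree at most $\delta$ in the first coordinate, which must then agree to order $i/\delta$ with one of the roots. Letting the point vary leaves codimension at least $i/2\delta$. If $\mult(f)\ge n$, then $f$ satisfies such conditions at distinct points with $n\le\sum i\le n+1$, and these jets are independent.
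\end{proof}

\begin{lemma}\label{lem:noinv}
If $2\mult(f)<m$, then $f^*\cF$ has no geometric invariants or coinvariants.
\end{lemma}

\begin{proof}
Let $D$ be the part of $\Delta(f)$ supported at the multiple roots, and let $a$ be a point that is not a root. Consider the affine space of $f'$ with $f'\equiv f\bmod D^2$ and $f'(a)=f(a)$. Let $B\ni f$ be the open subset where $\Delta(f')/D$ is squarefree. Over $B$ the roots form an \'etale divisor, so by tameness the invariants of $f'^*\cF$ form a lisse sheaf. This sheaf is constant, since it embeds in $\cF_{f(a)}$. For general $a'$, the map $f'\mapsto f'(a')$ is an affine linear surjection onto $W$, so it is surjective on fundamental groups over $W^\circ$. An invariant of $f^*\cF$ would thus give one of $\cF$. The statement on coinvariants follows by duality.
\end{proof}

Let $\Delta_i$ be the geometric factors of $\Delta$, and let $d_i$ be the codimension of the inertia invariants of $\cF$ along $\Delta_i$. By Lemma~\ref{lem:noinv} and \cite{Del}, $V$ is lisse and pure of weight $0$, of rank $\rho m-2d$, where $\rho=\sum d_i\deg\Delta_i$. Affine space has no nontrivial Galois covers of degree prime to $p$. Since $\cF$ is non-constant, this forces $\rho>0$ and $\delta\ge2$.

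Since $H^{2r}_c(W^\circ,\cF)=0$, there is a unitary matrix $\mathsf A$ such that
\begin{equation}\label{eq:mean}
Q^{-r}\sum_{e\in W^\circ(\F_Q)}\Tr(\Fr\,|\,\cF_e)=-Q^{-1/2}\Tr\mathsf A_Q+O(Q^{-1}),\qquad\mathsf A_Q=\mathsf A^{[\F_Q:\F_q]}.
\end{equation}

\begin{proposition}\label{prop:low}
There are numbers $\beta_\lambda=\beta_\lambda(Q)\ll Q^{-|\lambda|/7}$, with $\beta_\emptyset=1+o(1)$, for which the following holds. If $m\ge C(n+v+1)$, then the coefficients of degree at most $n$ in
\[
E_m\Bigl[\prod_j\det(1-y_j\Fr\,|\,V)^{-1}\Bigr]-H(0,y)\prod_j\det(1-y_j\mathsf A_Q)^{-1}\sum_\lambda\beta_\lambda s_\lambda(y)
\]
are $O(Q^{-v})$, for any number of variables $y_j$.
\end{proposition}

\begin{proof}
The expression inside $E_m$ is the product over the places $P$ of
\[
\prod_j\det\bigl(1-y_j^{\deg P}|P|^{-1/2}\Fr_P\,|\,\cG\bigr).
\]
A coefficient of degree $n$ is thus a sum, over effective divisors $D$ of degree $n$, of functions of $f\bmod D$ of size $O(Q^{-n/2})$. Detect $U_m$ by inclusion--exclusion over reduced divisors $D'$ with $D'^2\mid\Delta(f)$, truncated at $\deg D'\le J$. By Lemma~\ref{lem:codim}, the truncation costs $O(Q^{n/2}(Q^{-J/\delta}+Q^{J-m/2\delta}))$. If $m\ge n+2J$, then $f$ is uniformly distributed modulo $DD'^2$. The condition $P^2\mid\Delta(f)$ has density $O(|P|^{-2})$, so completing the sum over $D'$ costs $O(Q^{n/2-J})$. Take $J=\delta(n+v)$. Up to $O(Q^{-v})$, we obtain the product of the local averages.

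Let $|y_j|\le Q^{1/7}$ and $e=\deg P$. By \eqref{eq:mean} and the irreducibility of $\cF$, the local average at $P$ is
\[
1+|P|^{-1}\Bigl(\Tr\mathsf A_Q^e\sum_jy_j^e+\sum_{i<j}y_i^ey_j^e\Bigr)+O(|P|^{-15/14}),
\]
with $i\le j$ in the orthogonal case. The product over $P$ is therefore $H(0,y)\prod_j\det(1-y_j\mathsf A_Q)^{-1}$ times a symmetric holomorphic function of the form $1+O(Q^{-1/14})$. Cauchy's estimate bounds its coefficients.
\end{proof}

We determine the monodromy by Katz's method of moments \cite{Katz05}.

\begin{proposition}\label{prop:mono}
For $m\ge C$, Frobenius on $V^\fix$ has the eigenvalues of $\mathsf A$, and the geometric monodromy group of $V^\new$ is the full group $\mathrm{Sp}_R$ or $\mathrm O_R$. If $e$ is a geometric generic point of $W$, the monodromy group on $\{f\in U_m:f(\infty)=e\}$ is the same.
\end{proposition}

\begin{proof}
By \cite{Del}, $E_m$ of the trace on a pure lisse sheaf of weight $0$ is the trace on its geometric invariants, up to $o(1)$. The coefficient of $y_1$ in Proposition~\ref{prop:low} gives the first claim. In particular $\dim V^\fix\le C$. The coefficient of $y_1\cdots y_8$ then shows that the invariants of $(V^\new)^{\otimes8}$ have dimension $105$. For $R\ge8$, a reductive subgroup of $\mathrm{Sp}_R$ or $\mathrm O_R$ with this property contains the derived group \cite[Theorem 1.4]{GT}. The hypothesis on $\det V$ excludes $\mathrm{SO}_R$.

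The geometric generic fibres of $f\mapsto f(0)$ and $f\mapsto f(\infty)$ give two normal subgroups. They generate the whole group, since $f\mapsto(f(0),f(\infty))$ is a linear surjection. They are isomorphic as linear groups, by $t\mapsto1/t$. A proper closed normal subgroup is central or equal to $\mathrm{SO}_R$, so neither subgroup is proper.
\end{proof}

Combining both propositions with \eqref{eq:littlewood}, we obtain
\begin{equation}\label{eq:low}
E_m[\chi_\lambda]=\beta_\lambda+O(Q^{-v})\qquad\text{for }m\ge C(|\lambda|+v+1).
\end{equation}
Our task is to remove $|\lambda|$ from this condition.

\section{Degenerations}\label{sec:degen}

Let $z$ be a point of $A_m$ over an algebraically closed field, with $\Delta(z)\ne0$. Let $S$ be the henselization of $A_m$ at $z$ over that field, and put $S^\circ=S\times_{A_m}U_m$. Let $\Sigma\subset\PP^1$ be a finite set containing the multiple roots of $\Delta(z)$, and put $n_a=\ord_a\Delta(z)$. Set
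\[
\nu=1+\max w_i,\qquad L=\nu\delta.
\]

For $a\in\Sigma$ choose $i_a\in\{0,L\}$; if $a=\infty$, use $1/t$ as coordinate. Consider the scheme of pairs $(D,\,f\bmod D^\nu(t-a)^{i_a})$, where $D$ is monic of degree $n_a$ and divides $\Delta(f)$ with cofactor prime to $D$. Let $S_a$ be its henselization at the point given by $z$, and let $S_a^\circ$ be the locus where $D$ is squarefree. Hensel's lemma gives maps $S\to S_a$.

\begin{lemma}\label{lem:jets}
\textup{(i)} If $\sum_a(\nu n_a+i_a)\le m$, then the $S_a$ are regular and $S\to\prod S_a$ is the henselization of a smooth map.

\textup{(ii)} For any $m$, near $(z,a)$ and over $S^\circ$, the sheaf $\cG$ is pulled back from $S_a\times\PP^1$.
\end{lemma}

\begin{proof}
(i) The scheme of $f\in A_m$ equipped with pairwise coprime factors $D_a$ as above is \'etale over $A_m$. Near $z$, the Chinese remainder theorem makes it an affine space bundle over the product of the schemes of pairs.

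(ii) Let $f'$ be the remainder of $f$ modulo $D^\nu$, and let $\mathcal O$ be the henselian local ring at $(z,a)$. Then $f\equiv f'\bmod D^2$, and both $\Delta(f)$ and $\Delta(f')$ generate $D\mathcal O$. It suffices to identify $f^*\cF$ with $f'^*\cF$ over $\mathcal O[1/D]$. By Elkik's theorem \cite{Elk}, which says that finite \'etale covers of this ring are unchanged by $D$-adic completion of $\mathcal O$, we may complete.

Let $B$ be the integral closure of the coordinate ring of $W$ in a Galois cover of $W^\circ$ of degree prime to $p$. The Hasse derivatives $\partial^{[\alpha]}$ extend to $B[1/\Delta]$, and $\Delta^{|\alpha|}\partial^{[\alpha]}$ preserves $B$. The latter can be checked in codimension one, where it follows from Abhyankar's lemma. So the Taylor series $\sum(f-f')^\alpha\partial^{[\alpha]}$ converges and identifies the two pullbacks of the cover. These identifications are compatible as the cover varies.
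\end{proof}

Let $\Psi$ be the complex on $\{z\}\times\PP^1$ of nearby cycles of $\cG(1/2)$, taken at a geometric generic point of $S$. Thus $V=H^1(\PP^1,\Psi)$. Away from $\Sigma$ we have $\Psi=\cG(1/2)$, with trivial Galois action. The stalks of $\Psi$ lie in degrees $0$ and $1$. Put
\[
\Phi_a=H^1(\Psi_a),\qquad C_a=H^1_{\{a\}}(\PP^1,\Psi),\qquad K_a=\ker(V\to\Phi_a).
\]
For $\sigma$ in the Galois group, $\sigma-1$ vanishes on $\Psi$ away from $\Sigma$, so it factors uniquely through $\Psi\to\bigoplus\Psi_a$. This gives variation maps $\operatorname{var}_a(\sigma):\Phi_a\to C_a$ with
\begin{equation}\label{eq:var}
\sigma-1=\sum_a\bigl(V\to\Phi_a\xrightarrow{\operatorname{var}_a(\sigma)}C_a\to V\bigr).
\end{equation}
When a sheaf is locally acyclic outside a subscheme that is quasi-finite over the base, its nearby cycles commute with every base change (Deligne; see \cite[Proposition 6.1]{Org}). By Lemma~\ref{lem:jets}(ii), the spaces $\Phi_a$ and $C_a$, the map $C_a\to\Phi_a$ and the variation are therefore pulled back from $S_a^\circ$.

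We call $a$ a \emph{base point} of $z$ if $z=(t-a)\cdot h$, that is, if $(t-a)^{w_i}\mid z_i$ for all $i$. It is \emph{simple} if $n_a=\delta$, that is, if $h(a)\in W^\circ$.

\begin{lemma}\label{lem:split}
Suppose that $z^*\cF$ has no geometric invariants.

\textup{(i)} The map $\bigoplus C_a\to V$ is injective, and $V\to\bigoplus\Phi_a$ is surjective. On $S^\circ$ we have $V=V_0\oplus\bigoplus V_a$, where $V_0$ is constant and $V_a$ is pulled back from $S_a^\circ$. The summand $V_a$ contains $C_a$, and all other summands lie in $K_a$. Moreover $V_a$ is an extension of $\Phi_a$ by the constant sheaf $N_a=C_a\cap K_a$, of rank at most $d$.

\textup{(ii)} If $a$ is a base point, then $H^0(\Psi_a)=0$ and $C_a=K_a^\perp$. If $a$ is simple, then $N_a=\cF_{h(a)}(1/2)$.
\end{lemma}

\begin{proof}
(i) The kernel of the first map is a quotient of $H^0(\PP^1\setminus\Sigma,\Psi)=0$. The cokernel of the second embeds in $H^2(\PP^1,\mathcal H^0\Psi)=0$. Clearly $C_a\subset K_{a'}$ for $a'\ne a$. Form $V_a$ by adding to $C_a$ a subspace of $\bigcap_{a'\ne a}K_{a'}$ that maps isomorphically onto a complement of the image of $C_a$ in $\Phi_a$. Let $V_0$ be a complement of $\bigoplus N_a$ in $\bigcap K_a$. By \eqref{eq:var}, this is the required decomposition. With $\eta$ the punctured henselian neighbourhood of $a$, the exact sequence
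\begin{equation}\label{eq:local}
H^0(\Psi_a)\to H^0(\eta,\Psi)\to C_a\to\Phi_a\to H^1(\eta,\Psi)
\end{equation}
gives the claim on $N_a$.

(ii) The Milnor fibre is connected and $\cG$ has no punctual sections on it. So $H^0(\Psi_a)$ injects into the corresponding group at any generization of $(z,a)$. We may therefore take $z=(t-a)\cdot h$ with $(a,h)$ generic. Then $H^0(\Psi_a)$ is a subspace of $\cF_{h(a)}$. It is stable under the Galois group of the function field of the pairs $(a,h)$, which surjects onto $\pi_1(W^\circ)$. If it were nonzero, it would be everything. But the Milnor fibre meets every component of $\Delta=0$ transversally, so $\cF$ would be unramified, contrary to $\rho>0$.

Now \eqref{eq:local} identifies $N_a$. It also gives $\dim C_a\ge\dim\Phi_a$, because $H^0(\eta,\Psi)$ and $H^1(\eta,\Psi)$ have equal dimension. Cup product with a class supported at $a$ factors through $\Phi_a$, so $C_a\subset K_a^\perp$, and equality follows.
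\end{proof}

If a base point $a'$ of a point of $S$ specializes to $a$, restriction between Milnor fibres gives a factorization $V\to\Phi_a\to\Phi_{a'}$. Hence
\begin{equation}\label{eq:gen}
K_a\subset K_{a'},\qquad C_{a'}\subset C_a.
\end{equation}

We also need a lemma from invariant theory. Let $V$ be a vector space, with subspaces $X\subset V$ and $X'\subset V^\vee$. For $\eps\subset\{1,\dots,k\}$, let $\cZ_\eps(X,X')\subset\cZ(V)$ be the common kernel of the following operators: wedge product with $X$ on the exterior factors indexed by $\eps$, and contraction with $X'$ on all the other exterior and symmetric factors.

\begin{lemma}\label{lem:inv}
Let $G=\mathrm{Sp}(V')$ or $\mathrm O(V')$, according to the type of the family, act on $V=V'\oplus V''$, trivially on $V''$. Suppose that $X$ and $X'$ have dimension at most $\rho$ and contain no nonzero invariant vector. If $\dim V'\ge C$, then a $G$-invariant linear form $\varphi$ on $\cZ(V)$ that vanishes on $\cZ_\eps(X,X')$ for all $\eps\in\cE$ is zero.
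\end{lemma}

\begin{proof}
Let $e_{\pm1},\dots,e_{\pm\rho}$ be any mutually orthogonal hyperbolic pairs in $V'$. Choose a cocharacter of $G$ whose $\rho$ highest weight vectors are $e_1,\dots,e_\rho$, with distinct weights. The space $X$ injects into $V'$, and some isotropic subspace pairs perfectly with its image. The same holds for $X'$. So under the cocharacter, a generic translate of $(X,X')$ tends to a pair of subspaces of $\langle e_1,\dots,e_\rho\rangle$ and $\langle e_{-1}^*,\dots,e_{-\rho}^*\rangle$. The spaces $\cZ_\eps$ have constant graded dimension, so the vanishing of $\varphi$ passes to the limit. We conclude:
\begin{itemize}
\item[$(*)$] For $\eps\in\cE$, the form $\varphi$ kills every monomial that contains all of $e_{\pm1},\dots,e_{\pm\rho}$ in the exterior factors indexed by $\eps$, and none of them elsewhere.
\end{itemize}

Suppose $\varphi\ne0$. Then $\varphi$ is nonzero on a tensor whose symmetric factors are powers of $k$ vectors. Choose hyperbolic pairs $e_{\pm1},\dots,e_{\pm n}$ orthogonal to these vectors, with $n=4^k+2^k\rho$, and call their span $V_1$. Fixing the part of the tensor complementary to $V_1$, we obtain a nonzero form $\psi$ on $(\bigwedge V_1)^{\otimes k}$ that is invariant under the isometries of $V_1$.

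In a monomial, let $I_u^\pm$ be the set of factors containing $e_{\pm u}$. Among the monomials $\xi$ with $\psi(\xi)\ne0$, choose one that minimizes $\sum_u|I_u^+\triangle I_u^-|$. Invariance under the torus gives $|I_u^+|=|I_u^-|$.

Suppose that two indices $u\ne u'$ have the same pair $(I^+,I^-)$, with $I^+\ne I^-$. Pick $i\in I^+\setminus I^-$, and form $\xi'$ from $\xi$ by replacing $e_u$ with $e_{-u'}$ in the $i$th factor. Let $Y$ be the root vector given by $e_{-u'}\mapsto e_u$ and $e_{-u}\mapsto\pm e_{u'}$. Then $Y\xi'$ is $\pm\xi$ plus the terms in which $Y$ acts on a factor in $I^-\setminus I^+$. In each of those terms, the symmetric differences at $u$ and at $u'$ are both smaller by $2$. So $0=\psi(Y\xi')=\pm\psi(\xi)$, a contradiction.

Thus all but at most $4^k$ indices have $I_u^+=I_u^-$, and $\rho$ of them share the same set $\eps$. In the orthogonal case, exchanging $e_u$ and $e_{-u}$ multiplies $\xi$ by $(-1)^{|\eps|}$, so $\eps\in\cE$. This contradicts $(*)$.
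\end{proof}

\section{A recurrence in the degree}\label{sec:rec}

\subsection{A partial compactification}
Put $N=\dim A_m$ and $\kappa=\sum w_i-1\ge1$. Let $Y\subset A_m$ be the open set of $f$ with $\Delta(f)\ne0$ that have at most $m/2$ base points, all simple and in $\A^1$. The variety of pairs consisting of $f\in Y$ and a base point of $f$ is smooth. It is finite and unramified over $Y$, since $p\nmid w_i$. Its local branches have codimension $\kappa$, and they meet transversally because the jets involved are independent.

Blow up the product of the ideals of these branches. Then remove the closure of the set of $f\notin U_m$ without base points, and call the result $\pi:U'\to A_m$. The variety $U'$ is smooth, and the complement of $\jmath:U_m\to U'$ is a normal crossings divisor. Its image lies in the union of the strata
\[
Y_j=\{g\cdot h:\ h\in U_{m-j},\ g\text{ monic, squarefree, of degree $j$, prime to }\Delta(h)\},
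\]
for $j\le m/2$. Indeed, any other multiple root lies on a branch of the discriminant that has been removed. The stratum $Y_j$ has codimension $\kappa j$. The fibre of $\pi$ over $f\in Y_j$ is $\prod_aB_a$, taken over the base points, where $B_a$ is open in $\PP^{\kappa-1}$. The variety $B_a$ depends only on $f\bmod(t-a)^L$, is unchanged when this jet is scaled by a unit, and is nonempty for a generic jet.

Let $T$ be the set of base points of $f=g\cdot h\in Y_j$. For $F\subset T$, write $C_F$ and $N_F$ for the sums over $a\in F$, and $K_F$ for the intersection. Lemma~\ref{lem:split} gives
\begin{equation}\label{eq:neck}
0\to N_T\to K_T\to V_h\to0.
\end{equation}
Thus $\sum_a\dim\Phi_a=j(\rho-d)$. Comparing with $j=1$, we see that the inclusions \eqref{eq:gen} are equalities for these simple base points.

Given a labelling $(\eps_a)\in\cE^T$, form the subspace $\bigcap_a\cZ_{\eps_a}(C_a,\Phi_a^\vee)$ of $\cZ(V)$. With $F_i=\{a:i\in\eps_a\}$, it is
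\begin{equation}\label{eq:E}
\bigotimes_{i=1}^k\Bigl(\det C_{F_i}\otimes\textstyle\bigwedge(K_{T\setminus F_i}/C_{F_i})\Bigr)\otimes(\operatorname{Sym}K_T)^{\otimes k}.
\end{equation}
The space $C_a/N_a$ is nondegenerate of dimension $\rho-2d$, so $\det(C_a/N_a)^{\otimes|\eps_a|}$ is canonically trivial. By \eqref{eq:var}, the local monodromy therefore fixes \eqref{eq:E} pointwise. The graded pieces of $K_{T\setminus F}/C_F$ are $N_{T\setminus F}$, $V_h$ and $N_F^\vee$. Hence \eqref{eq:E} has a filtration with associated graded
\begin{equation}\label{eq:gr}
\cZ(V_h)\otimes\bigotimes_{a\in T}\cZ(N_a),
\end{equation}
where, for $i\in\eps_a$, the space $\bigwedge^uN_a$ in the $i$th factor is placed in degree $\rho-u$. Note that $N_a$ has weight $-1$.

These subspaces grow under generization. So there is a graded sheaf $\cM$ on $U'$ that extends $\cZ(V)$ and whose stalks are the direct sums of \eqref{eq:E} over all labellings. Formally, the subspaces form a subsheaf of $\jmath_*\cZ(V)$ on the \'etale space of labellings of the boundary branches, and $\cM$ is its $!$-pushforward. We always work in one graded piece at a time.

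We must also allow congruence conditions. Let $D$ be a reduced divisor on $\A^1$ over $\F_Q$, and put $\mathcal O_D=\F_Q[t]/D^L$. A \emph{weight modulo $D$} is a function $\omega$ on $W(\mathcal O_D)$ that is invariant under $\mathcal O_D^\times$. We write $\|\omega\|$ for the mean of $|\omega|$. Implied constants will be uniform in $\omega$, and in $D$ of given degree.

For now, let $\omega$ be the indicator function of an orbit without base points on $D$. View the orbit map as a morphism from the algebraic group of units. Let $\cW$ be the compactly supported direct image of $\Ql[2L\deg D]$ under it, pulled back to $A_m$. It lies in degrees $\le0$, has weights $\le2L\deg D$, and has trace function equal to a positive integer times $\omega$. Define
\[
\cR=R\pi_!(\cM\otimes R\jmath_*\Ql)\otimes\cW.
\]

\subsection{Vanishing of cohomology}

\begin{proposition}\label{prop:vanish}
If $\deg D\le cm$, then $H^{2N-i}_c(A_m,\cR)=0$ for $i<cm$.
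\end{proposition}

\begin{proof}
Put $\cS=R\mathcal Hom(\cR,\Ql)$. We must show that $H^i(A_m,\cS)=0$ for $i<cm$. Since $\cS$ is equivariant for the contracting action of $\mathbb G_m$, this group is the stalk $\mathcal H^i(\cS)_0$.

Let $b$ be a constant, chosen in Step 3, and let $M=\lfloor c_1m\rfloor$ with $c_1$ small in terms of $b$. Choose $M$ points of $\A^1(\overline\F_q)$ outside $D$. Let $A'\subset A_m$ be the linear subspace of those $f$ that satisfy
\[
f\equiv(t-a)^b\cdot e_a\mod(t-a)^{Lb}\qquad\text{for some }e_a\in W,
\]
at each chosen point $a$. The map $(e_a):A'\to W^M$ is a linear surjection. Let $i$ be least with $\mathcal H^i(\cS|_{A'})\ne0$. Let $z$ be a generic point of the support of this sheaf, of codimension $s$ in $A'$. As $0\in A'$, it suffices to derive a contradiction from $i<M/(\kappa+1)$.

\emph{Step 1: $s\le\kappa i$.} On $Y_j$ the complex $\cR$ lies in degrees $\le(2\kappa-1)j$. So $\cS$ is an iterated extension of complexes
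\[
\cS_j\in D^{\ge j}\cap{}^pD^{\ge N-(\kappa-1)j}.
\]
By Artin's theorem, restriction to a hyperplane lowers the perverse degree by at most one \cite[4.1.10]{BBD}. The costalk of $\cS_j|_{A'}$ at $z$ therefore lies in degrees at least $\max(j,\,s-(\kappa-1)j)\ge s/\kappa$. By the choice of $i$ and $z$, the costalk of $\cS|_{A'}$ at $z$ is nonzero in degree $i$. Hence $s\le\kappa i<M$.

\emph{Step 2: factorization at $z$.} The point $z$ has codimension at most $(1+rLb)M$ in $A_m$. By Lemma~\ref{lem:codim}, $\mult(z)\le2\delta(1+rLb)M$. If $c_1$ and $c$ are small, Lemmas~\ref{lem:noinv}, \ref{lem:jets} and~\ref{lem:split} all apply at a geometric point over $z$. We take $\Sigma$ to consist of the multiple roots and the points of $D$, with $i_a=L$ at the points of $D$ and $i_a=0$ elsewhere.

Base points and branches of the discriminant near $a$ are defined on $S_a$. So over $S$, the space $U'$ is pulled back from a product of spaces $\pi_a:U'_a\to S_a$. We have $\cZ(V)=\cZ(V_0)\otimes\bigotimes\cZ(V_a)$, and by \eqref{eq:gen} the subspaces \eqref{eq:E} factor accordingly. The same is true of $R\jmath_*\Ql$ and $\cW$. By smooth base change and the K\"unneth formula, $\cS_z$ is a direct sum of tensor products $\bigotimes_{a\in\Sigma}\cS^{(a)}$, where $\cS^{(a)}$ is the stalk of the same construction made on $S_a$ with $V_a$. As in Step 1, each $\cS^{(a)}$ lies in degrees $\ge0$.

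For at least $M-s$ of the chosen points, $e_a(z)$ lies over the generic point of $W$. We claim that $H^0(\cS^{(a)})=0$ at these points. This gives $i\ge M-s\ge M-\kappa i$, which is the desired contradiction.

\emph{Step 3: the claim.} As $\pi_a$ is a map between smooth spaces of the same dimension, duality identifies $\cS^{(a)}$ with the stalk of $R\pi_{a*}R\mathcal Hom(\cM,\jmath_!\Ql)$. An element of $H^0(\cS^{(a)})$ is thus a linear form $\varphi$ on $\cZ(V_a)$ that is invariant under $\pi_1(S_a^\circ)$ and vanishes on $\cZ_\eps(C_{a'},\Phi_{a'}^\vee)$ for every $\eps\in\cE$ and every boundary branch $a'$.

Translate $a$ to $0$ and put $e=e_a(z)$. The point $z_0=t^b\cdot e$ of the slice $\{f\in A_b:f(\infty)=e\}$ has the same jet as $z$, so the henselization of the slice at $z_0$ maps to $S_a$. The action $f(t)\mapsto u^b\cdot f(t/u)$ contracts the slice to $z_0$, and $V$ is equivariant for it. So the local monodromy at $z_0$ is the global monodromy of the slice. By Proposition~\ref{prop:mono}, it acts on $V'=V^\new$ (in degree $b$) through the full classical group $G$.

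At $z_0$ the complex $\Psi$ is constant on $\PP^1\setminus\{0\}$. Hence $V$, in degree $b$, embeds in $\Phi_a$ with constant cokernel of rank at most $d$. Under this subgroup of $\pi_1(S_a^\circ)$, the composition factors of $V_a$ are therefore $V'$ and at most $d'=2d+\dim V^\fix$ trivial ones. The Zariski closure of the subgroup has a Levi factor $G$. It fixes $\varphi$, and under it $V_a=V'\oplus V''$, with $V''$ trivial of dimension at most $d'$.

Deform $(t-a)^b\cdot e$ to $\prod_{u=1}^b(t-a_u)\cdot h$, with the $a_u$ and $h$ generic. By Lemma~\ref{lem:jets}(i), this gives a point of $S$ lying in $Y_b$, with all $B_{a_u}$ nonempty. By Lemma~\ref{lem:split}(i), the subspaces $C_{a_u}\subset V_a$ are independent, and so are the $\Phi_{a_u}^\vee\subset V_a^\vee$. At most $d'$ of each kind contain a nonzero $G$-invariant vector. Choose $b>2d'$ large enough for Proposition~\ref{prop:mono} and Lemma~\ref{lem:inv}. Then that lemma applies to some $a_u$ and gives $\varphi=0$.
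\end{proof}

\subsection{The recurrence}
For a finite place $P\nmid\Delta(h)$ of degree $e$, put
\[
\theta_P(h)=\Bigl(1-\frac1{|P|}\Bigr)\frac{\#B_P}{|P|^{\kappa-1}}\sum_{\eps\in\cE}x^{\rho e\eps}\,
\frac{\prod_i\det(1-(x_\eps)_i^e\,\Fr_P\,|\,N_P)}{\prod_j\det(1-y_j^e\,\Fr_P\,|\,N_P)}.
\]
Here $N_P=\cF_{h(P)}(1/2)$, and $\#B_P$ counts points over the residue field of $P$. Put $\theta_P(h)=0$ if $P\mid\Delta(h)$. The coefficients of $\theta_P$ are weights modulo $P$, and
\begin{equation}\label{eq:theta}
\Bigl\|\theta_P-\sum_\eps x^{\rho e\eps}\Bigr\|\ll|P|^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:relation}
Let $\omega$ be the indicator function of an orbit, and let $\deg D\le cm$. For $J\le m/2$,
\[
\sum_{j\le J}\ \sum_{g}E_{m-j}\Bigl[\omega Z\prod_{P\mid g}\frac{-\theta_P}{|P|}\Bigr]\ll Q^{L\deg D+1-cJ},
\]
where $g$ runs over monic squarefree polynomials of degree $j$ prime to $D$.
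\end{proposition}

\begin{proof}
If the orbit has a base point on $D$, the sum is zero, so assume that it has none. At $g\cdot h$, the complex $R\jmath_*\Ql$ has trace $\prod_{P\mid g}(1-|P|)$. Also $N=\dim A_{m-j}+(\kappa+1)j$. By \eqref{eq:gr}, the $j$th term is $Q^{-N}\sum_{Y_j(\F_Q)}\Tr\cR$, divided by a positive integer and by the graded character of $\cZ(V^\fix)$. Neither divisor depends on $j$.

We bound the weights of $H^{2N-i}_c(Y_j,\cR)$ in two ways. Write them as $2N+2L\deg D-u$. Since $R^n\jmath_*\Ql$ has weight $2n\le n+j$, Deligne's theorem gives $u\ge i-j$.

We claim also that $u\ge j/|\cE|-1$. Filter $\cR|_{Y_j}$ by \eqref{eq:gr} and by cohomological degree. A graded piece assigns to each base point $a$ a label, a piece of $\cZ(N_a)$, one of $\Ql$ and $\Ql(-1)[-1]$, and a group $H^n_c(B_a)$. Call $a$ \emph{plain} if it carries the degree zero piece of $\cZ(N_a)$, the factor $\Ql(-1)[-1]$, and $H_c^{2\kappa-2}(B_a)$. A plain point contributes weight $2\kappa$, and any other point contributes at most $2\kappa-1$.

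If $j'$ points are not plain, then some label is carried by $n\ge(j-j')/|\cE|$ plain points. Fix $h$ and all other points, and let these $n$ points vary. They range over the configuration space of an open subset $X\subset\A^1$. All other factors are constant there, since they are invariant under scaling by units. Exchanging two of the points acts by $(-1)^{\rho|\eps|}=1$ on \eqref{eq:gr}, and by $-1$ on the factors $\Ql(-1)[-1]$. The cohomology of this fibre is therefore the sign-isotypic part of $H_c^*(X)^{\otimes n}$, which lies in degrees $\le n+1$ rather than $\le2n$. So $u\ge j'+n-1$, which proves the claim.

By the claim, the strata with $j>J$ contribute $O(Q^{L\deg D+1-cJ})$. By Proposition~\ref{prop:vanish}, only $i\ge cm$ contributes to the sum over all strata. For such $i$, the two bounds give $u\ge i/(2|\cE|)-1$. The complexes $\cR$ form a constructible family as $D$ and the orbit vary, so their Betti numbers are bounded independently of $Q$, $D$ and $\omega$. The trace formula completes the proof.
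\end{proof}

Let $\tau$ be the shift $(\tau X)_m=X_{m-1}$, and put
\[
\fD=\prod_{\eps\in\cE}(1-x^{\rho\eps}\tau).
\]

\begin{proposition}\label{prop:rec}
For $v\ge0$, any weight $\omega$ modulo $D$, and $m\ge C(2v+\deg D+1)$,
\[
\fD E_m[\omega Z]\ll\|\omega\|\,Q^{-v/2}.
\]
\end{proposition}

\begin{proof}
The coefficients of $Z(\Theta_f)$ are bounded, so $E_m[\omega Z]\ll\|\omega\|$ when $m\ge L\deg D$. This trivial bound settles $v=0$.

The product of $1-u^{\deg P}/|P|$ over the finite places is $1-u$. So we may write
\[
\prod_{P\nmid D}\Bigl(1-\frac{\theta_P\tau^{\deg P}}{|P|}\Bigr)=\fD\sum_{n\ge0}\eta_n\tau^n,\qquad\eta_0=1,
\]
where the last series is obtained by dividing the Euler factor at each $P$ by $\prod_\eps(1-(x^{\rho\eps}\tau)^{\deg P}/|P|)$. In the resulting factor, the coefficient of $\tau^{j\deg P}$ is $O(|P|^{-j})$. For $j=1$ and $P\nmid D$, it has norm $O(|P|^{-3/2})$ by \eqref{eq:theta}. Hence $\omega\eta_n$ is a sum of weights whose moduli have degree at most $\deg D+n$, and whose norms add up to $O(\|\omega\|Q^{-n/2})$.

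Now let $v\ge1$ and argue by induction. Decompose $\omega$ into orbits; the coefficients have total size at most $\|\omega\|Q^{rL\deg D}$. Apply Proposition~\ref{prop:relation}, with $J$ a large multiple of $v+\deg D+1$. If $C$ is large compared with that multiple, the trivial bound applies to all terms with $n\ge v$. We obtain
\[
\sum_{n=0}^{v-1}\fD E_{m-n}[\omega\eta_nZ]\ll\|\omega\|Q^{-v/2}.
\]
For $n\ge1$ we have $m-n\ge C(2(v-n)+\deg D+n+1)$. The induction hypothesis then bounds the $n$th term by $\|\omega\|Q^{-n/2}Q^{-(v-n)/2}$. Only $n=0$ remains.
\end{proof}

\begin{corollary}\label{cor:uniform}
If $m\ge C(v+1)$, then $E_m[\chi_\lambda]=\beta_\lambda+O(Q^{-v/2})$ for every irreducible character of $G_m$ with $\lambda$ in the hook.
\end{corollary}

\begin{proof}
For $|\mu|\ge4v$ we have $\beta_\mu\ll Q^{-v/2}$. It therefore suffices to show that
\[
X_m=E_m[Z]-\sum_{|\mu|<4v}\beta_\mu\int_{G_m}Z\chi_\mu\dd U
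\]
is $O(Q^{-v/2})$. Fix a monomial in $y$ and take its coefficient. Then apply any linear form on the space of sequences indexed by $Q$ that kills the sequences of size $O(Q^{-v/2})$. This turns $X_m$ into an element of $\mathbb C[x]$, and we must show that it is zero.

Recall that $R-\rho m$ is constant. By Proposition~\ref{prop:rec} and \eqref{eq:haar}, $\fD X_m=0$ for $m\ge C(v+1)$. In this range we thus have
\[
X_m=\sum_{\eps\in\cE}x^{\eps R}\,Y_\eps(x)
\]
for unique rational functions $Y_\eps$. By \eqref{eq:low}, each coefficient of $X_m$ vanishes for large $m$. Clearing denominators and letting $m\to\infty$ gives $Y_\emptyset=0$. For $\eps\in\cE$, the functional equation gives $X_m(x)=x^{\eps R}X_m(x_\eps)$. Hence $Y_\eps(x)=Y_\emptyset(x_\eps)=0$.
\end{proof}

\section{Explicit error terms and the Betti bound}\label{sec:betti}

So far the implied constants have depended on $m$ and $\lambda$. To return to a fixed field, we count Frobenius eigenvalues.

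\begin{proposition}\label{prop:betti}
If $\Pi$ is a graded piece of $\cZ(V)$ of total degree $n$, then
\[
\sum_i\dim H^i_c(U_m,\Pi)\le(2+n/m)^{Cm}.
\]
\end{proposition}

\begin{proof}
We work over $\overline\F_q$ and first reduce to Euler characteristics, following \cite{Katz01}. Let $\Lambda_i\subset A_m$ be a generic affine subspace of dimension $i$. By the affine weak Lefschetz theorem, restriction to $U_m\cap\Lambda_i$ is injective on $H^i$ and bijective in lower degrees. So
\[
h^i(U_m,\Pi)\le|\chi(U_m\cap\Lambda_i,\Pi)|+\sum_{j<i}h^j(U_m,\Pi).
\]
At the cost of a factor $2^{N+1}$, it suffices to bound these Euler characteristics.

Say that two virtual sheaves have the same wild ramification if, on each stratum of some stratification, their Brauer characters agree on the wild elements of the fundamental group in the sense of \cite{Vid}. These elements include the identity, lie in pro-$p$ subgroups, and are stable under powers. Vidal's theorem \cite{Vid} states that this relation is preserved by pullback and by $Rf_!$; in particular, it implies equality of Euler characteristics. It is also preserved by tensor, exterior and symmetric powers, since their characters are polynomials in the traces of powers.

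The monodromy of $\cG$ has order prime to $p$ on each stratum of $U_m\times\PP^1$. So $\cG$ has the same wild ramification as the piecewise constant sheaf with the same ranks. Hence $V$ has the same wild ramification as $\sum d_i\mathcal P_i-2d$, where $\mathcal P_i$ is the permutation sheaf on the roots of $\Delta_i(f)$. Symmetric powers of $\mathcal P_i$ are permutation sheaves on multisets of roots. Since $p$ is odd, exterior powers may be replaced by permutation sheaves on subsets. We are left with at most $(n+2)^C$ finite \'etale covers of $U_m\cap\Lambda_i$, each parametrizing at most $C$ multisets of roots, of size at most $n$.

Encode a multiset by the sets $B_0\supset B_1\supset\cdots$, where $B_j$ consists of the roots of multiplicity at least $2^j$, together with the subset of $B_{j+1}$ where the $j$th binary digit of the multiplicity is $1$. Then $|B_j|\le\min(\delta m,n/2^j)$, so $\sum|B_j|\le Cm\log(2+n/m)$. Stratify by the sizes of these sets and by the behaviour at $\infty$. This gives at most $(2+n/m)^{Cm}$ pieces.

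On each piece, an inclusion of sets is a divisibility of monic polynomials, which is expressed by quadratic equations using the cofactor. Squarefreeness of $\Delta(f)$ is expressed by a B\'ezout identity and the inverse of a leading coefficient. So each piece is cut out by equations of degree at most $C$ in at most $Cm\log(2+n/m)$ variables. By \cite[\S1.1]{WZ}, a subvariety of $\A^s$ cut out by equations of degree at most $e$ has total compactly supported Betti number at most $3(24e+12)^s$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
For $\lambda$ in the hook, the sheaf with trace $\chi_\lambda(\Theta_f)$ is a summand of a graded piece of $\cZ(V)$ of degree $|\lambda|$. By the trace formula and Proposition~\ref{prop:betti},
\[
E_m[\chi_\lambda]=\sum\pm\alpha^{[\F_Q:\F_q]},
\]
with at most $(2+|\lambda|/m)^{Cm}$ terms. By \cite{Del}, each $|\alpha|$ equals $q^{-u/2}$ for an integer $u\ge0$. Let $\gamma_\lambda^{(u)}(m)$ be the signed sum of the $\alpha$ with a given $u$.

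A signed power sum can be $o(Q^{-u/2})$ only if its terms with $|\alpha|\ge q^{-u/2}$ cancel in pairs. So Corollary~\ref{cor:uniform} shows that, for $m\ge C(u+2)$, the number $\gamma_\lambda^{(u)}(m)=\gamma_\lambda^{(u)}$ is independent of $m$, and that it vanishes if $u<2|\lambda|/7$. For $u\ge2|\lambda|/7$ we evaluate it at $m=\lceil C(u+2)\rceil$, which gives $|\gamma_\lambda^{(u)}|\le C^{u+1}q^{-u/2}$.

For $q\ge q_0$, the sum $\gamma_\lambda'=\sum_u\gamma_\lambda^{(u)}$ therefore satisfies $|\gamma_\lambda'|\le Cq^{-|\lambda|/8}$, and $|\gamma'_\emptyset-1|\le Cq^{-1/2}$. At $Q=q$, the remaining eigenvalues all have $u\ge cm$, so
\[
|E_m[\chi_\lambda]-\gamma'_\lambda|\le(2+|\lambda|/m)^{Cm}q^{-cm}.
\]
Dividing by $E_m[1]$ gives the theorem, with $\gamma_\lambda=\gamma'_\lambda/\gamma'_\emptyset$.
\end{proof}

\end{document}
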